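\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathfrak n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\ab}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Global rigidity without hyperbolicity]{Global Rigidity of Higher Rank Actions on Tori and Nilmanifolds without Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

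\begin{abstract}
Every topological conjugacy between a $C^\infty$ action of $\Z^k$ and a genuinely higher rank action by automorphisms of a torus or nilmanifold is a $C^\infty$ diffeomorphism. Neither action is required to contain an Anosov element.
\end{abstract}

\maketitle

\section{Introduction}

An automorphism of a torus is ergodic when none of its eigenvalues is a root of unity. It is Anosov only under the stronger condition that none of them has modulus one. More generally, let $X=N/\Lambda$ be a {\em nilmanifold}, the quotient of a simply connected nilpotent Lie group by a lattice. An automorphism of $X$ is ergodic for Haar measure exactly when the induced automorphism of the maximal torus factor is.

A diffeomorphism which is topologically conjugate to an ergodic automorphism can be very different from it. Its periodic orbits may have other eigenvalues, or may even be neutral \cite{Ka}. It may fail to be Anosov although it is H\"older conjugate to an Anosov automorphism \cite{Go}. We show that none of this survives in higher rank.

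\begin{theorem}\label{main}
Let $\rho$ be an action of $\Z^k$, $k\ge2$, by automorphisms of a nilmanifold $X$. Assume that all nonzero elements of some subgroup $\Z^2\subset\Z^k$ act ergodically. Let $\alpha$ be a $C^\infty$ action of $\Z^k$ on a closed manifold $M$, and let $\phi:M\to X$ be a homeomorphism with $\phi\circ\alpha(a)=\rho(a)\circ\phi$ for all $a$. Then $\phi$ is a $C^\infty$ diffeomorphism.
\end{theorem}

The assumption on $\rho$ is equivalent to the absence of rank one factors, that is, to $\rho$ being {\em genuinely higher rank} \cite{St,RHW}. Products of the examples above show that it cannot be dropped. We may restate the theorem as follows.

\begin{corollary}
A genuinely higher rank action by automorphisms of a nilmanifold is smooth for exactly one smooth structure on the underlying topological manifold.
\end{corollary}

Only the subgroup $\Z^2$ matters, so the theorem holds for actions of any group containing it. Passing to a finite index subgroup and a finite cover, we can also apply it to affine actions with a finite orbit on infranilmanifolds.

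Fisher, Kalinin and Spatzier \cite{FKS} proved that $\phi$ is smooth if $\alpha$ has an Anosov element in every Weyl chamber, following work of Rodriguez Hertz \cite{RH07} on actions of large rank. Rodriguez Hertz and Wang \cite{RHW} showed that one Anosov element suffices; see \cite{Sp} for a recent account. In these results $\phi$ is supplied by the theorem of Franks and Manning, so they are special cases of Theorem \ref{main}. Their proofs rely on the H\"older continuity of $\phi^{\pm1}$ and on continuous invariant foliations with smooth leaves. We assume neither. Moreover, we allow actions $\rho$ in which {\em every} element has eigenvalues of modulus one. For such actions on tori, Damjanovi\'c and Katok \cite{DK} proved local rigidity by a KAM scheme. Sandfeldt \cite{Sa} proved global rigidity for certain partially hyperbolic actions with one-dimensional center. For smooth actions of maximal rank without uniform hyperbolicity, conjugacies that are smooth along almost every stable leaf were found in \cite{KK,KRH}.

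The neutral directions are handled by a result about a single map, which may be of independent interest.

\begin{theorem}\label{center}
Let $g$ be an ergodic automorphism of a nilmanifold $X$, let $f$ be a $C^\infty$ diffeomorphism of $M$, and let $\psi:X\to M$ be a homeomorphism with $\psi\circ g=f\circ\psi$. Suppose that $\psi$ is $C^\infty$ along the stable and unstable leaves of $g$, with uniformly bounded derivatives of each order. Then $\psi$ is a $C^\infty$ diffeomorphism.
\end{theorem}

Here is an outline of the proofs, with $\psi=\phi^{-1}$. The Pesin stable manifolds of $f=\alpha(g)$ are mapped by $\phi$ into linear stable leaves, but they could a priori have smaller dimension and wild images. We consider all continua contained in these images. On a suitable subspace, some elements of $\Z^2$ tend to infinity while their linear parts tend to the identity. Mixing then makes the family of continua independent of the base point, and so these continua generate a subgroup along which $\psi$ takes values in Pesin manifolds. A second application of the same principle shows that $\psi$ is polynomial along this subgroup in normal form coordinates. The use of almost isometric elements together with normal forms goes back to Katok and Spatzier \cite{KS97}, and to Kalinin and Katok \cite{KK} in the nonuniform setting. Uniform bounds follow from a rescaling argument in the spirit of Yomdin \cite{Yo}.

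For Theorem \ref{center} we study the return maps of the stable and unstable holonomies to a small neighborhood of one typical point. Such maps were linearized by KAM methods, near a toral automorphism, by Rodriguez Hertz \cite{RH05}. We average them instead, as Herman \cite{He} did for circle maps. A dimension count shows that the average is a local diffeomorphism, and that it approximates $\phi$ to high order. Exponential mixing then spreads the regularity from one point to all of $X$, by polynomial interpolation similar to that of Journ\'e \cite{Jo}.

Section \ref{prelim} collects the results we quote. Section \ref{stable}, the only one that uses higher rank, proves smoothness along stable leaves. Sections \ref{holonomy} and \ref{average} treat the holonomies and their averages, and Section \ref{final} completes both proofs.

{\it Epilogue}: Our result does not settle the conjecture of Katok and Spatzier on arbitrary manifolds, since we start from a topological conjugacy. Injectivity of $\phi$ is essential: blowing up a fixed point as in \cite{KL} gives smooth actions that are only semiconjugate to $\rho$. Following \cite{KRH}, one may still ask:

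\begin{question}
Suppose a smooth action on a torus is homotopic to a genuinely higher rank Anosov action by automorphisms. Is the semiconjugacy a diffeomorphism on some nonempty open set?
\end{question}

\section{Preliminaries}\label{prelim}

We write $m$ for the Haar probability measure on $X$, and put $q=\dim X$, $\psi=\phi^{-1}$ and $\mu=\psi_*m$. We embed $M$ in a Euclidean space. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Automorphisms of nilmanifolds}
Give $N$ a right invariant Riemannian metric and put $|b|=\dist(e,b)$. Balls in $N$ are doubling, and $\|\log b\|\le C(1+|b|)^C$. Polynomials on $N$ and its connected subgroups are defined through $\log$. We use the same letter for an automorphism of $X$, of $N$ and of the Lie algebra $\n$, so that $g(by)=g(b)g(y)$.

For an ergodic automorphism $g$, let $\n=\n^s\oplus\n^c\oplus\n^u$ be the splitting by eigenvalues of modulus less than, equal to and greater than one. Let $N^s,N^c,N^u$ be the corresponding subgroups. Since $N^c$ normalizes $N^s$ and $N^u$, the connected subgroup $H$ generated by $N^s$ and $N^u$ is normal in $N$.

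By Gorodnik and Spatzier \cite{GS1,GS2}, $g$ is exponentially mixing on Lipschitz functions, and a $\Z^2$-action by ergodic automorphisms is mixing. For tori see also \cite[Section 4]{FKS}.

\begin{lemma}\label{dense}
There is $C$ with the following property. If $r$ is small, $n=\lceil C\log(1/r)\rceil$ and $y,z\in X$, then $g^n(uy)\in B(z,r/2)$ for some $u\in N^u$ with $|u|\le r^2$.
\end{lemma}

\begin{proof}
Exponential mixing applied to two bump functions gives $b$ with $|b|\le r^3$ and $g^n(by)\in B(z,r/4)$. Write $b=b'u$ with $b'\in N^sN^c$ and $u\in N^u$. Then $|u|\le r^2$ and $|g^nb'|\le Cn^Cr^3<r/4$.
\end{proof}

In particular, for a larger $C$, every ball of radius $r^{-C}$ in an $N^u$-orbit is $r$-dense in $X$. So $N^u$, and likewise $N^s$, acts minimally.

\subsection{Smoothness along subgroups}\label{along}
We call $\psi$ {\em smooth along} a connected subgroup $U$ if the maps $u\mapsto\psi(uy)$ are $C^\infty$ on $U$, with derivatives near $e$ bounded uniformly in $y$. These derivatives are then continuous in $y$. We use two standard facts.

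(S) If $\psi$ is smooth along subgroups whose Lie algebras generate that of $U$, then it is smooth along $U$. Indeed, by the subelliptic regularity theorem of \cite{KS94}, a function on $U$ is smooth if it has continuous derivatives of all orders along each of a set of generating invariant vector fields. Uniform bounds follow from the closed graph theorem.

(I) Given $k$ and $l$, there are finitely many points in the unit ball of $\R^l$ such that Lagrange interpolation in degree $<k$ is uniformly well posed at all sufficiently nearby nodes $e_i$. Thus
\[
w(ru)=\textstyle\sum_i\ell_i(u)\,w(re_i)+O(r^k\|w\|_{C^k})\qquad(|u|\le1)
\]
with uniformly bounded polynomials $\ell_i$.

\subsection{Stable manifolds and normal forms}\label{pesin}
Let $f=\psi g\psi^{-1}$ be smooth, with $g$ ergodic. Let $TM=\cE^s\oplus\cE^c\oplus\cE^u$ be the Oseledets splitting of $(f,\mu)$ according to the sign of the exponents. Fix $\beta>0$ smaller than the moduli of all nonzero exponents of $f$ and $g$. By Pesin theory \cite{BP}, for almost every $x$ the set
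\[
W^s(x)=\{x':\dist(f^nx',f^nx)=O(e^{-\beta n})\text{ as }n\to+\infty\}
\]
is an immersed manifold tangent to $\cE^s$. It is exhausted by the compact discs $f^{-n}W^s_{loc}(f^nx)$, and a set on which the above estimate is uniform lies in all but finitely many of these discs. The map $\phi$ sends $W^s_{loc}(\psi y)$ continuously and injectively into a bounded part of the leaf $N^sy$. Hence
\begin{equation}\label{dim}
\dim\cE^s\le\dim N^s,\qquad\text{and similarly}\qquad\dim\cE^u\le\dim N^u .
\end{equation}

Let $-\chi_1,\dots,-\chi_l$ be the negative exponents of $f$. Give weight $\chi_i$ to the linear coordinates on the $i$th Oseledets space. A polynomial map is of {\em sub-resonance type} if composition with it does not increase weights. By Kalinin and Sadovskaya \cite[Theorem 2.5, Corollary 2.4]{KaSa}, there is a measurable family of $C^\infty$ diffeomorphisms $\cH_x:W^s(x)\to\cE^s_x$, defined on a full measure union of stable manifolds, with two properties. The maps $\cH_{x'}\cH_x^{-1}$ for $x'\in W^s(x)$ are of sub-resonance type. So are the maps $\cH_{f'x}f'\cH_x^{-1}$, for any $\mu$-preserving diffeomorphism $f'$ commuting with $f$.

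Let $\cP_x$ be the space of functions on $W^s(x)$ that are polynomials of weight at most $\max\chi_i$ in the chart $\cH_x$. It is finite dimensional and contains the coordinates of $\cH_x$. It depends only on the leaf, and $\cP_{f'x}\circ f'=\cP_x$.

\section{Regularity along stable leaves}\label{stable}

In this section we restrict the actions of Theorem \ref{main} to $\Z^2$ and write $a$ for $\rho(a)$. ``Invariant'' means invariant under $\Z^2$. We fix a nonzero $g\in\Z^2$ and put $f=\alpha(g)$.

\begin{proposition}\label{leaves}
The map $\psi$ is smooth along $N^s$.
\end{proposition}

Consider the invariant subgroup
\[
S=\{v\in N^s:\psi(vy)\in W^s(\psi y)\text{ for almost every }y\}.
\]
For a connected invariant subgroup $V\subset S$ and almost every $y$, let $\cP_y(V)$ consist of the functions $v\mapsto\zeta(\psi(vy))$ with $\zeta\in\cP_{\psi y}$. It is a finite dimensional subspace of the space $L^0(V)$ of measurable functions modulo null sets. For $a\in\Z^2$, $v_0\in V$ and almost every $y$,
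\begin{equation}\label{cov}
\cP_{ay}(V)\circ a=\cP_y(V),\qquad\cP_{v_0y}(V)=\{\theta(\,\cdot\,v_0):\theta\in\cP_y(V)\}.
\end{equation}
We call $V$ {\em admissible} if $\cP_y(V)$ consists of polynomials for almost every $y$. The trivial group is admissible. We will show that admissibility implies smoothness, and that any admissible $V\neq N^s$ lies in a larger admissible group. This will prove the proposition.

\subsection{Uniform estimates}

\begin{lemma}\label{uniform}
If $V$ is admissible, then $\psi$ is smooth along $V$.
\end{lemma}

\begin{proof}
For almost every $y$, the continuous map $\Psi_y(v)=\psi(vy)$ agrees almost everywhere with the composition of a polynomial and $\cH_{\psi y}^{-1}$. So it is smooth. Identify $V$ with its Lie algebra, with a Euclidean norm in which $\|g\|\le\vartheta<1$. Let $\hat f$ be a compactly supported smooth extension of $f^{-1}$ to the ambient space. Then $\Psi_y=\hat f\circ\Psi_{gy}\circ g$.

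Fix $k$ with $\vartheta^k\|D\hat f\|<1/4$ and put $A(y)=r^k\sup_{|v|\le r}\|D^k\Psi_y(v)\|$. By uniform continuity of $\psi$, the function $w(v)=\Psi_{gy}(rv)-\psi(gy)$ is bounded on the unit ball by a number $\epsilon\le1$, independent of $y$, which tends to $0$ with $r$. Interpolation gives
\[
\|D^jw\|\le C_k\,\epsilon^{1-j/k}(A(gy)+1)^{j/k}.
\]
So a product of at least two derivatives of $w$ of total order $k$ is at most $C_k\epsilon(A(gy)+1)$. By the chain rule, for small $r$,
\[
A(y)\le\vartheta^k(\|D\hat f\|+C_k\epsilon)(A(gy)+1)\le\tfrac12(A(gy)+1).
\]
Thus $A(y)\le1+2^{-n}A(g^ny)$, and $A\le1$ almost everywhere by recurrence. This holds for all large $k$. The resulting bounds pass to all $y$ by continuity of $\psi$.
\end{proof}

\subsection{Continua in stable manifolds}

The next lemma is the only place where we use the rank.

\begin{lemma}\label{mixing}
{\rm(a)} Let $E\ne0$ be a finite dimensional representation of $\Z^2$ in which $g$ has spectral radius less than one. Suppose that every limit of operators $a|_E$ is zero or invertible. Then there are $a_j\to\infty$ in $\Z^2$ with $a_j|_E\to\mathrm{Id}$.

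{\rm(b)} Let $\Z^2$ act on a separable metric space, and let $a_j\to\infty$ converge pointwise to the identity on it. Then any measurable family of closed subsets with $\cK_{ay}=a\cK_y$ is constant almost everywhere.
\end{lemma}

\begin{proof}
(a) Take $a$ independent of $g$. For each $i$ choose $t_i\in\Z$ with $1\le\|g^{t_i}a^i|_E\|\le\|g^{-1}|_E\|$. A subsequence converges to an invertible operator. Take quotients of distant terms of this subsequence.

(b) For an open set $\mathcal U$, let $Y=\{y:\cK_y\cap\mathcal U\ne\emptyset\}$. If $y\in Y$, then $a_jy\in Y$ for large $j$. So $m(Y\cap a_j^{-1}Y)\to m(Y)$, and mixing gives $m(Y)=m(Y)^2$. Now let $\mathcal U$ run through a countable base.
\end{proof}

A {\em continuum} is a compact connected set. For $N=\R^l$, the following lemma is contained in \cite{BJJ}.

\begin{lemma}\label{continuum}
The abstract group generated by a continuum $Z\subset N$ containing $e$ is a closed connected subgroup.
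\end{lemma}

\begin{proof}
First let $0\in Z\subset\R^l$, and suppose $Z$ contains a basis $v_1,\dots,v_l$. Join $0$ to $v_i$ by a path $\gamma_i$ in the $\epsilon$-neighborhood of $Z$, and extend it by $\gamma_i(t+1)=\gamma_i(t)+v_i$. The map $(t_i)\mapsto\sum\gamma_i(t_i)$ is at bounded distance from a linear isomorphism, so it is onto. Letting $\epsilon\to0$, we see that the closed set $Z+\dots+Z+\sum\Z v_i$, with $l$ copies of $Z$, is all of $\R^l$.

In general, let $U$ be the smallest closed connected subgroup containing $Z$. By the first case, the group generated by $Z$ maps onto $U/[U,U]$. Since $U$ is nilpotent, this group is $U$.
\end{proof}

\begin{lemma}\label{enlarge}
Let $V\ne N^s$ be admissible. There is a connected invariant subgroup $F\subset S$ containing $V$ as a normal subgroup, such that $F/V$ is a nonzero vector group on which $\Z^2$ acts irreducibly.
\end{lemma}

\begin{proof}
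The space of cosets $Vv$ in $N^s$ has global polynomial coordinates. Consider the left $V$-invariant polynomials on $N^s$ that vanish at $e$ and have degree at most some large constant. Evaluation embeds $V\backslash N^s$ properly and equivariantly in the dual $\bar E$ of this space. The trivial coset goes to $0$, and $g$ has spectral radius less than one on $\bar E$. Fix a continuous section $s:V\backslash N^s\to N^s$ with $s(0)=e$.

Let $\cK_y$ be the family of continua $Z\subset V\backslash N^s\subset\bar E$ containing $0$ such that
\[
\sup_{v\in s(Z)}\dist\big(f^n\psi(vy),f^n\psi(y)\big)=O(e^{-\beta n}).
\]
By Lemma \ref{uniform}, $\psi$ is Lipschitz along $V$, so $\cK_y$ does not depend on the section. Since $\alpha(a)$ is Lipschitz and commutes with $f$, we get $\cK_{ay}=a\cK_y$.

{\em The family $\cK_y$ is closed in the Hausdorff metric, for almost every $y$.} Let $x=\psi(y)$, and let $Z_i\in\cK_y$ converge. The diameters of the sets $f^n\psi(s(Z_i)y)$ tend to $0$ as $n\to\infty$, uniformly in $i$. By recurrence there is $n$ for which none of these sets meets the boundary of $W^s_{loc}(f^nx)$. Each of them is connected, contains $f^nx$, and lies in a compact disc in $W^s(f^nx)$. So all of them lie in the compact set $W^s_{loc}(f^nx)$, and so does their limit.

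Call an invariant subspace $E\subset\bar E$ {\em realized} if, for almost every $y$, some continuum $Z\neq\{0\}$ in $\cK_y$ lies in $E$. By ergodicity it suffices to check this on a set of positive measure.

{\em The space $\bar E$ is realized.} Otherwise $W^s_{loc}(\psi y)\subset\psi(Vy)$ almost everywhere. Since also $\psi(Vy)\subset W^s(\psi y)$, the stable manifolds are the images of the $V$-orbits. By Ledrappier and Young \cite[Corollary 5.3]{LY}, $h_\mu(f)$ can be computed from the conditional measures on stable manifolds. These now correspond to Haar measure on $V$, so
\[
h_\mu(f)=-\log|\det g|_{\mathrm{Lie}\,V}|<-\log|\det g|_{\n^s}|=h_m(g).
\]
This is absurd, since $\psi$ is an isomorphism of the two systems.

Let $E$ be a minimal realized subspace. Suppose that $a_j|_E\to\Pi$, where $\Pi$ is nonzero and singular. Its kernel and image are proper invariant subspaces of $E$. The kernel is not realized. So there are $R$ and a set $Y$ of positive measure such that, for $y\in Y$, some $Z\in\cK_y$ lies in the $R$-ball of $E$ and has $\operatorname{diam}\Pi Z\ge1/R$. For a positive measure set of $z$ we have $a_j^{-1}z\in Y$ infinitely often. For these $j$ the family $\cK_z$ contains $a_jZ_j$, with $Z_j$ as just described. As $\cK_z$ is closed, it contains a nontrivial continuum in the image of $\Pi$. This contradicts minimality.

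Both parts of Lemma \ref{mixing} now apply, and show that the continua of $\cK_y$ lying in $E$ do not depend on $y$. So there is $Z\ne\{0\}$ with $s(Z)\subset S$. Let $S_0$ be the group generated by all continua in $S$ through $e$. By Lemma \ref{continuum} it is closed and connected. It is invariant and strictly contains $V$. The normalizer of $V$ in $S_0$ is connected and strictly larger than $V$. Let $F/V$ be an irreducible subspace of the center of its quotient by $V$.
\end{proof}

\subsection{Polynomial structure}

\begin{lemma}
The group $F$ of Lemma \ref{enlarge} is admissible.
\end{lemma}

\begin{proof}
Put $Q=F/V$ and choose a polynomial section $s:Q\to F$. Since $V$ is admissible, the functions in $\cP_y(F)$ are polynomial on almost every coset of $V$. The degrees are bounded by ergodicity of $g$. Let $\cP_y^{(j)}$ be the span of their $j$-fold derivatives along right invariant vector fields from $\mathrm{Lie}\,V$. These spaces satisfy \eqref{cov} and vanish for large $j$.

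Suppose $F$ is not admissible. Let $j\ge0$ be the largest integer for which $\cP_y^{(j)}$ contains a function that is not a polynomial. By ergodicity, $j$ does not depend on $y$. For $\theta\in\cP_y^{(j)}$, all first derivatives of $\theta$ along $V$ are polynomials on $F$, again of bounded degree. Integrating them along one-parameter subgroups, we find that $\theta(vs(t))-\theta(s(t))$ is a polynomial in $(v,t)\in V\times Q$ of bounded degree. Choose a finite dimensional space $\mathcal Q$ of polynomials on $F$ which contains all these and is invariant under $\Z^2$ and right translations. Put
\[
\cS_y=\{\theta\in L^0(Q):\text{the lift of $\theta$ to $F$ lies in }\cP_y^{(j)}+\mathcal Q\}.
\]
This space is finite dimensional, contains a function that is not a polynomial, and transforms as in \eqref{cov}.

The group $\Z^2$ acts on $Q$ by real or complex scalars. So Lemma \ref{mixing}(a) applies to $Q$, and part (b) applies to the closed subsets $\cS_y$ of $L^0(Q)$. Hence $\cS_y=\cS$ is constant. By \eqref{cov}, $\cS$ is invariant under $g$ and under all translations of $Q$. The translations form a continuous representation on $\cS$. Its finitely many weights are permuted by the contraction $g$, so they vanish and the representation is unipotent. Thus $\cS$ consists of polynomials, a contradiction.
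\end{proof}

This completes the proof of Proposition \ref{leaves}.

\section{Holonomies in the neutral direction}\label{holonomy}

From now on we work under the hypotheses of Theorem \ref{center}. By (S), $\psi$ is smooth along $H$. Being injective, it is immersive along $N^s$ and $N^u$ on nonempty open sets, by the constant rank theorem. These sets are $g$-invariant, so they have full measure. Since $D\psi(\n^s)\subset\cE^s$ and $D\psi(\n^u)\subset\cE^u$, it follows from \eqref{dim} that both inclusions are equalities. Hence $\dim\cE^c=\dim N^c$. We identify $\cE^c$ with a Euclidean space by a measurable orthonormal frame.

We say that an assertion holds {\em on large sets} if, for every $\eta>0$, it holds with uniform constants on some compact set $K\subset X$ with $m(K)>1-\eta$. By the theorems of Egorov and Lusin, countably many measurable estimates can be made uniform in this sense.

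\begin{definition}
Consider a family of local maps $R$, each with a base point $x$ and a {\em size} $\ell\ge1$. The family is {\em tame} if for every $p\in\mathbb N$ there is $r_p>0$ with the following property. Whenever $r\le r_p$ and $\ell\le r^{-p}$, the map $R$ is defined on $B(x,r)$, and it differs there by at most $r^p$ from a map of $C^p$ norm at most $r^{-1/p}$.
\end{definition}

Tameness is unaffected by polynomial changes of size. It is preserved by boundedly many compositions that respect base points. To see this, use the definition with a much larger $p$, at radius $r$ for the inner map and at radius $r^{1/2}$ for the outer one.

\subsection{Center charts}

\begin{lemma}\label{charts}
For almost every $y$ there are a smooth embedded disc $\sigma_y$ tangent to $\cE^c$ at $\sigma_y(0)=\psi(y)$, and a homeomorphism $\omega_y$ from a neighborhood of $e$ in $N^c$ to a neighborhood of $0$ in $\cE^c$, with the following properties on large sets $K$.

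{\rm(a)} We have $\psi(dy)=\sigma_y(\omega_y(d))+O(|\omega_y(d)|^p)$ for every $p$, and $|\omega_y(d)|\le C\dist(\psi(dy),\psi(y))$.

{\rm(b)} The maps $\omega_{g^ny}\circ g^n\circ\omega_y^{-1}$ with $y,g^ny\in K$ and $n\in\Z$, of size $e^{|n|}$, form a tame family.
\end{lemma}

\begin{proof}
In exponential coordinates, look for an invariant formal graph over $\cE^c$ with values in $\cE^s\oplus\cE^u$. Its term of degree $j$ has to solve a linear cohomological equation whose right side is a polynomial in the lower terms. The relevant cocycle acts on $\operatorname{Hom}(\operatorname{Sym}^j\cE^c,\cE^s\oplus\cE^u)$ and has nonzero exponents. Summing over the past in its contracted directions, and over the future in its expanded ones, we obtain inductively a measurable solution that grows subexponentially along orbits. Choose $\sigma_y$ with this Taylor series, measurably in $y$.

Truncation at degree $k$ gives maps $\sigma^k_y$ and polynomials $P_y$ with
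\[
f\circ\sigma_y^k=\sigma^k_{gy}\circ P_y+O(|w|^{k+1}).
\]
The coefficients and the error constants are subexponential along orbits. Fix $A$, let $y\in K$ and $0\le j\le A\log(1/r)$, and put $P^j_y=P_{g^{j-1}y}\circ\dots\circ P_y$. The linear parts of these compositions and their inverses have norm $r^{-o(1)}$ as $r\to0$. After conjugation by them, each factor has the form $\mathrm{Id}+O(r^{-o(1)}|w|^2)$. So for every $\epsilon>0$ and small $r$, $P_y^j$ is bounded on the complex ball of radius $r^\epsilon$. By Cauchy's estimates, each derivative of $P^j_y$ is at most $r^{-o(1)}$ on $B(0,r)$. Adding up the errors of the single steps, we get
\begin{equation}\label{shadow}
\dist\big(f^j\sigma_y(w),\ \sigma^k_{g^jy}(P^j_yw)\big)\le r^{k-CA}\qquad(|w|\le r),
\end{equation}
where $C$ depends only on the Lipschitz constants of $f^{\pm1}$. The same holds in negative time.

For small $d\in N^c$, the plaque $\{\psi(udy):u\in N^sN^u\text{ small}\}$ is $C^1$ close to the plaque for $d=e$, which is transverse to $\sigma_y$. So it meets $\sigma_y$ in a single point, which we call $\sigma_y(\omega_y(d))$. This defines the local homeomorphism $\omega_y$. Transversality gives the second estimate in (a).

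Let $w=\omega_y(d)$ and $r=|w|$, and write $\sigma_y(w)=\psi(udy)$. Take $k$ much larger than $A$. By \eqref{shadow}, $f^j\sigma_y(w)$ stays within $r^{1/2}$ of $\psi(g^jy)$ for $|j|\le A\log(1/r)$. Since $\phi$ is uniformly continuous, $g^j(ud)$ stays near $e$ for all these $j$. This forces $|u|\le Cr^{\beta A}$. As $A$ is arbitrary and $\psi$ is Lipschitz along $H$, (a) follows.

For (b), let $|w|\le r$ and $|n|\le p\log(1/r)$. Again $g^n(ud)$ is near $e$, and $|g^nu|\le e^{C|n|}|u|$ is smaller than any power of $r$. Hence $\psi(g^n(dy))=f^n\sigma_y(w)+O(r^{2p})$. Let $\pi$ be a smooth left inverse of $\sigma_{g^ny}$. By \eqref{shadow} with $k$ large and by (a) at $g^ny$,
\[
\omega_{g^ny}(g^nd)=\pi\big(\sigma^k_{g^ny}(P^n_yw)\big)+O(r^{2p}).\qedhere
\]
\end{proof}

\subsection{Transition maps}

Let $Y_1,\dots,Y_l$ be the union of a basis of $\n^s$ and a basis of $\n^u$. A {\em path} is a finite sequence of points of $X$, each obtained from the previous one by some $\exp(tY_i)$.

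\begin{lemma}\label{paths}
Given a measurable set $K$, there is $K'\subset K$ with $m(X\setminus K')\le Cm(X\setminus K)$ and the following property. Any two points $y,hy\in K'$ with $h\in H$ are joined by a path with at most $C$ steps, all of length at most $C(1+|h|)^C$, whose vertices lie in $K$.
\end{lemma}

\begin{proof}
Lift the $Y_i$ to generators of a free nilpotent group covering $H$. By Chow's theorem, some product $\Phi(t)=\exp(t_JY_{i_J})\cdots\exp(t_1Y_{i_1})$ is a submersion into this group at some point. Being polynomial, it is a submersion almost everywhere. So for $t$ uniform in $[-1,1]^J$, the law of $\Phi(t)$ has a density. We now use the dilations of the free group and the continuity of translations in $L^1$. They show that for $t$ uniform in $[-T,T]^J$ with $T=C(1+|h|)^C$, the laws of $\Phi(t)$ and $\Phi(t)h$ in $H$ differ by at most $1/2$ on every set.

Apply the maximal inequality for the flows $\exp(tY_i)$ $J$ times in succession. This gives $K'$ such that, for $y\in K'$ and every $T$, the random path from $y$ to $\Phi(t)y$ has all its vertices in $K$ with probability at least $9/10$. So one such path from $y$ and one from $hy$ have the same endpoint.
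\end{proof}

\begin{lemma}\label{centertrans}
On large sets $K$, the maps $\omega_{hy}\circ\omega_y^{-1}$ with $h\in H$ and $y,hy\in K$, of size $1+|h|$, form a tame family.
\end{lemma}

\begin{proof}
By Lemma \ref{paths} and symmetry, it suffices to treat $h\in N^s$. Let $K_0$ be a large set for Lemma \ref{charts}. Choose $K\subset K_0$ so that, for all large $n_0$, the orbit of each point of $K$ lies in $K_0$ at more than half of the times in $[n_0,2n_0]$.

Fix $p$ and let $|h|\le r^{-p}$. There is $n\le Cp\log(1/r)$ such that $z=g^ny$ and $z'=g^n(hy)$ lie in $K_0$ and $v=g^nh$ has $|v|\le r^{2p}$. For small $d\in N^c$ we have $dz'=(dvd^{-1})dz$, and so $\psi(dz')=\psi(dz)+O(r^{2p})$. By Lemma \ref{charts}(a) at $z$ and $z'$,
\[
\sigma_{z'}(\omega_{z'}(d))=\sigma_z(\omega_z(d))+O(r^{2p})\qquad\text{if }|\omega_z(d)|\le r^{1/2}.
\]
Thus on this ball $\omega_{z'}\omega_z^{-1}$ is within $O(r^{2p})$ of a map with bounded derivatives. Now apply Lemma \ref{charts}(b) to the outer factors in
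\[
\omega_{hy}\omega_y^{-1}=(\omega_{hy}g^{-n}\omega_{z'}^{-1})\circ(\omega_{z'}\omega_z^{-1})\circ(\omega_zg^n\omega_y^{-1}).\qedhere
\]
\end{proof}

For $y,y'\in X$, define a local homeomorphism of $M$, based at $\psi(y)$, by
\[
R_{y,y'}(\psi(by))=\psi(by')\qquad(b\in N\text{ near }e).
\]

\begin{proposition}\label{tame}
On large sets $K$, the maps $R_{y,hy}$ with $h\in H$ and $y,hy\in K$, of size $1+|h|$, form a tame family.
\end{proposition}

\begin{proof}
Let $K_1$ be a large set for Lemmas \ref{charts} and \ref{centertrans}. Choose $K\subset K_1$ so that the density of $K_1$ in small $H$-balls around points of $K$ tends uniformly to one. For $y\in K$, put
\[
\Xi_y(u,w)=\psi\big(\omega_y^{-1}(w)\,u\,y\big)\qquad(u\in H\text{ near }e).
\]
We claim that $\Xi_y$ has Taylor expansions of all orders at $(e,0)$, uniformly in $y$.

Since $H$ is normal, $\Xi_y$ is uniformly smooth in $u$. Fix $p$. For small $r$, apply (I) in the variable $u$, with nodes $u_i$ of size at most $r$ such that $u_iy\in K_1$. By Lemmas \ref{charts}(a) and \ref{centertrans}, each $\Xi_y(u_i,\cdot)$ is within $O(r^p)$ of a polynomial of bounded degree on $B(0,r)$. So $\Xi_y$ is within $O(r^p)$ of a polynomial of bounded degree on the $r$-ball. The coefficients of degree $j$ of the polynomials for $r$ and $r/2$ differ by $O(r^{p-j})$. Summing over dyadic scales gives an expansion with error $O(r^{p-1})$, which proves the claim.

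Now restrict $u$ to $N^sN^u$. Then $\Xi_y$ is a homeomorphism onto a neighborhood of $\psi(y)$. Its linear part is invertible, since it is given by $D\psi$ on $\n^s\oplus\n^u$ and by $D\sigma_y$ on $\cE^c$. So $\Xi_y^{-1}$ also has uniform Taylor expansions of all orders, and both families are tame. It remains to note that
\[
R_{y,hy}=\Xi_{hy}\circ(\mathrm{Id}\times\omega_{hy}\omega_y^{-1})\circ\Xi_y^{-1}.\qedhere
\]
\end{proof}

\section{Averaging the return maps}\label{average}

\begin{proposition}\label{point}
There is a point $y\in X$ with the following property. For every $s>0$ there is $k$ such that, for all small $t$, the map $b\mapsto\psi(by)$ is within $t^s$ of a polynomial of degree at most $k$ on $\{|b|\le t\}$.
\end{proposition}

\begin{proof}
Let $K$ be a set for Proposition \ref{tame} whose complement has very small measure. The balls $H_L=\{h\in H:|h|\le L\}$ are doubling, and we write $v(L)$ for their volume. By the maximal ergodic inequality \cite{Te}, we can fix $y\in K$ such that the proportion of $h\in H_L$ with $hy\notin K$ is less than a small constant $\eta$, for all $L\ge1$. Put $x=\psi(y)$.

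Let $\Lambda_y$ be the stabilizer of $y$ in $N$. The set
\[
\cG=\{\xi=(b,\lambda)\in N\times\Lambda_y:\ b\lambda^{-1}\in H\}
\]
is a closed nilpotent subgroup of $N\times\Lambda_y$. We call its Haar measure, which is bi-invariant, {\em mass}. The map $\xi\mapsto h=b\lambda^{-1}$ locally preserves Haar measure, and $by=hy$. For fixed $R\ge\operatorname{diam}X$, this map sends $\{|b|\le R,\ |\lambda|\le L\}$ with bounded multiplicity onto a set between $H_{L-R}$ and $H_{L+R}$. So for large $L$ the mass of this set is comparable to $v(L)$. Call $\xi$ {\em good} if $by\in K$. The elements of the set that are not good have mass at most $C\eta v(L)$.

For $b$ in a fixed small ball about $e$, put $\ab b=\dist(\psi(by),x)$. Then $\ab b\to0$ if and only if $b\to e$. Let $T_b=R_{y,by}$, so that $T_b\psi(dy)=\psi(dby)$.

Fix a large integer $p$, let $r$ be small in terms of $p$, and put $L=r^{-p}$. {\em In this proof the constants $C$ do not depend on $p$.}

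\smallskip
{\bf Step 1}: {\em All returns are almost smooth.} Let $\xi=(b,\lambda)$ with $|\lambda|\le2L$, and suppose that $\ab d\le r$ and $\ab{db}\le r$ for some $d$. We claim that on $B(x,r)$ the map $T_b$ is within $L^{-1}$ of a map of $C^p$ norm at most $r^{-1/2}$. In particular,
\begin{equation}\label{lip}
\dist(T_bx',T_bx'')\le r^{-1/2}\dist(x',x'')+2L^{-1}\qquad(x',x''\in B(x,r)).
\end{equation}

As $\eta$ is small, there is $\xi'=(b',\lambda')$ with $|b'|\le\operatorname{diam}X$ and $|\lambda'|\le L$ such that both $\xi'$ and $\xi\xi'$ are good. Put $y_1=b'y$ and $y_2=by_1$. Then $T_b=R_{y_1,y}\circ R_{y,y_2}$. The images of $B(x,r)$ under $R_{y,y_1}$ and $R_{y,y_2}$ have diameter at most $r^{2/3}$, and they share the point $\psi(dby_1)$. So the second image lies in $B(\psi(y_1),r^{1/2})$. The claim follows from Proposition \ref{tame}, applied with a parameter much larger than $p$.

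\smallskip
{\bf Step 2}: {\em Counting returns.} Let $L^{1/4}\le L'\le L/2$ and $L^{-1}\le\delta\le r^3$. We first show that
\begin{equation}\label{many}
\operatorname{mass}\{\xi:|\lambda|\le2L',\ \ab b\le\delta/r\}\ge c\,\delta^q\,v(L').
\end{equation}
Consider the good $\xi'$ with $|b'|\le\operatorname{diam}X$ and $|\lambda'|\le L'$. Since $\dim M=q$, there is a set of them of mass at least $c\delta^qv(L')$ for which all $\psi(b'y)$ lie in one $\delta$-ball and all $b'$ lie in one small ball of fixed radius. Fix $\xi_1$ in this set and put $y_1=b_1y$. The map $R_{y_1,y}$ sends $\psi(b'y)$ to $\psi(b'b_1^{-1}y)$. By Proposition \ref{tame}, the elements $\xi'\xi_1^{-1}$ belong to the set in \eqref{many}.

On the other hand, there is $\kappa\in(0,1/2)$, independent of $p$, such that every ball $B$ of radius $\epsilon=(L')^{-\kappa}$ near $e$ satisfies
\begin{equation}\label{few}
\operatorname{mass}\{\xi:|\lambda|\le2L',\ b\in B\}\le C\epsilon^q\,v(L').
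\end{equation}
Indeed, by Lemma \ref{dense}, the first coordinates of the elements of $\cG$ with $|\lambda|\le L'$ are $\epsilon$-dense in the unit ball of $N$. So the set in \eqref{few} has $c\epsilon^{-q}$ disjoint right translates inside a set of mass $Cv(L')$.

\smallskip
{\bf Step 3}: {\em The average.} Let $\chi$ be a bump function at scale $r$, supported in $B(x,r)$ and equal to $1$ on $B(x,r/2)$. Let $\theta(\lambda)=\max(0,\min(1,2-|\lambda|/L))$. For $\ab d\le r^2$ define a measure on $N$ by
\[
\nu_d=\frac1{v(L)}\int\theta(\lambda)\,\chi(\psi(dby))\,\delta_{b^{-1}}\,d\xi ,
\]
where the integral runs over those $\xi$ with $b$ in our small ball. By \eqref{many} with $\delta=r^3$ and by \eqref{lip}, its total mass lies between $r^C$ and $C$.

A compactly supported positive measure $\nu$ on $N$ has a unique {\em barycenter} $\bar b$, defined by $\int\log(z\bar b^{-1})\,d\nu(z)=0$. Solving this equation successively along the lower central series shows that $\bar b$ is a polynomial in finitely many normalized moments of $\nu$. It commutes with right translations.

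Step 1 applies to every $\xi$ that contributes to $\nu_d$. So each moment of $\nu_d$, as a function of $\psi(dy)$, is within $CL^{-1}/r$ of a function whose $j$th derivative is $O(r^{-2j})$ for $j<p$. Hence the barycenter of $\nu_d$ equals $\Theta(\psi(dy))+O(L^{-1/2})$ for a map $\Theta:B(x,r^2)\to N$ with
\begin{equation}\label{deriv}
\|D^j\Theta\|\le r^{-Cj}\qquad(1\le j<p).
\end{equation}

Let $\xi_0=(b_0,\lambda_0)\in\cG$ with $|\lambda_0|\le L^{1/2}$. The substitution $\xi\mapsto\xi_0\xi$ shows that $\nu_{db_0}$ differs from the right translate of $\nu_d$ by $b_0$ by $O(L^{-1/2})$ in total variation. Therefore
\begin{equation}\label{equiv}
\Theta(\psi(db_0y))=\Theta(\psi(dy))\,b_0+O(L^{-1/3})\qquad\text{if }\ab d,\ab{db_0}\le r^2 .
\end{equation}
Multiplying $\Theta$ on the left by a constant, we may assume that $\Theta(x)=e$.

\smallskip
{\bf Step 4}: {\em The average is nondegenerate.} From now on let $L'=L^{1/4}$ and $\delta=L^{-\kappa/8}$, so that $\epsilon=\delta^2$ in \eqref{few}. Since $p$ is large, $\delta$ is much smaller than all the powers $r^C$ that occur. Let $\mathcal D$ consist of the elements of the set in \eqref{many} and their inverses. By \eqref{lip}, $\ab b\le\delta/r^2$ on $\mathcal D$. By \eqref{deriv} and \eqref{equiv} with $d=e$, in a chart at $x$,
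\begin{equation}\label{linear}
\log b=D\Theta(x)(\psi(by)-x)+O(\delta^2r^{-C}),\qquad|b|\le\delta r^{-C}\qquad(\xi\in\mathcal D).
\end{equation}
Suppose that all these vectors $\log b$ lie within $t\delta$ of a hyperplane, where $t\ge\delta$. Then they are covered by $r^{-C}t\delta^{-q}$ balls of radius $\delta^2$. Comparing \eqref{many} with \eqref{few} gives $t\ge r^C$. As $\mathcal D$ is symmetric, we conclude:
\begin{equation}\label{span}
\text{for each unit vector $w\in\n$ there is $\xi\in\mathcal D$ with }\ w\cdot\log b\le-r^C\delta .
\end{equation}
Together with \eqref{linear}, this gives $\|D\Theta(x)^{-1}\|\le r^{-C}$. So $\Theta$ is a diffeomorphism on $B(x,r_1)$, where $r_1=r^{C_1}\le r^2$, and its inverse also satisfies \eqref{deriv}.

\smallskip
{\bf Step 5}: {\em The average approximates the conjugacy.} Let $\ab d\le r_2=r^{C_2}$, where $C_2$ is large and independent of $p$. Put $z_0=\Theta(\psi(dy))$. As long as $|z_i|>\delta^{2/3}$, use \eqref{span} in the direction of $\log z_i$ to choose $\xi_i\in\mathcal D$, and put $z_{i+1}=z_ib_i$. Since
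\[
\log z_{i+1}=\log z_i+\log b_i+O(|z_i|\,|b_i|),
\]
each step decreases $\|\log z_i\|$ by at least $r^C\delta/2$. So the process stops after $J\le L^{1/8}$ steps. The second coordinates of all the products $\xi_0\cdots\xi_i$ have length at most $L^{1/2}$.

Put $d_i=db_0\cdots b_{i-1}$. We show by induction that $\ab{d_i}\le rr_1$. If this holds for $i$, then \eqref{lip} gives $\ab{d_{i+1}}\le r_1$. So \eqref{equiv}, applied to $\xi_0\cdots\xi_i$, yields $\Theta(\psi(d_{i+1}y))=z_{i+1}+O(L^{-1/3})$. By Step 4,
\[
\ab{d_{i+1}}\le r^{-C}(|z_{i+1}|+L^{-1/3})\le rr_1 .
\]
For the last step, the same estimate gives $\ab{d_J}\le\delta^{1/2}$. Since $d=d_Jz_J^{-1}z_0$, we have proved the following: if $\ab d\le r_2$, then there is $d'$ with
\begin{equation}\label{step}
\ab{d'}\le\delta^{1/2},\qquad\dist\big(d,\Theta(\psi(dy))\big)\le|d'|+\delta^{1/2}.
\end{equation}

We still have to bound $|d'|$, and we have no modulus of continuity for $\phi$. So we repeat the construction with $r$ replaced by $r_{(j)}=r^{2^j}$, $j\ge1$. This replaces $\delta$ by $\delta_j=\delta^{2^j}$. If $\ab d\le\delta_{j-1}^{1/2}=\delta_j^{1/4}$, then \eqref{deriv} and \eqref{step} at this scale give $d'$ with
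\[
\ab{d'}\le\delta_j^{1/2},\qquad|d|\le|d'|+\delta_j^{1/2}+r_{(j)}^{-C}\delta_j^{1/4}\le|d'|+\delta_j^{1/5}.
\]
On iteration the remainders tend to $e$, by continuity of $\phi$. So $\ab d\le\delta^{1/2}$ implies $|d|\le\sum_{j\ge1}\delta_j^{1/5}\le\delta^{1/3}$. Returning to \eqref{step}, we get
\[
\dist\big(d,\Theta(\psi(dy))\big)\le2\delta^{1/3}\qquad\text{if }\ab d\le r_2 .
\]

In particular, $\ab d=r_2$ implies $|d|\ge r^C$. By connectedness, a ball $\{|d|\le r^{C_3}\}$ is contained in $\{\ab d<r_2\}$. On it, $\psi(dy)=\Theta^{-1}(d)+O(r^{-C}\delta^{1/3})$. Finally, replace $\Theta^{-1}$ by its Taylor polynomial of degree $p-2$ on the ball of radius $t=r^{C_4}$, with $C_4$ large and independent of $p$. The total error is at most $\delta^{1/4}=t^{p\kappa/(32C_4)}$. Since $p$ is arbitrary, the proposition follows.
\end{proof}

\section{Regularity and the proofs of the theorems}\label{final}

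\begin{proof}[Proof of Theorem \ref{center}]
We first show that $\psi$ is smooth. Let $z$ be the point given by Proposition \ref{point}, and fix a large integer $s$. For small $r$, let $Q_r$ be a polynomial of bounded degree with $|\psi(bz)-Q_r(b)|\le r^s$ for $|b|\le r$. Its $j$th derivative on this ball is $O(r^{-j})$. Below, $C$ does not depend on $s$.

Fix a unit vector $Y\in\n$ and consider the finite difference
\[
\Delta_t(y)=\sum_{i=0}^s(-1)^i\binom si\psi(\exp(itY)y).
\]
Let $n$ be as in Lemma \ref{dense}, and suppose that $g^ny=bz$ with $|b|\le r/2$. Let $\hat f$ be a compactly supported smooth extension of $f^{-1}$. The $j$th derivative of $\hat f^{\,n}$ is $O(e^{Cnj})$. For $|\tau|\le r^C$ we have
\[
\psi(\exp(\tau Y)y)=\hat f^{\,n}\big(Q_r(\exp(\tau g^nY)\,b)\big)+O(r^{s-C}),
\]
and the $s$th derivative in $\tau$ of the first term is $O(r^{-Cs})$. So if $t=r^{C'}$, with $C'$ large and independent of $s$, then $\Delta_t(y)=O(r^{s-C})$.

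By Lemma \ref{dense}, the points $y$ for which we have proved this are $r^2$-dense in every $N^u$-orbit. Since $H$ is normal, $\Delta_t$ is smooth along $N^u$, uniformly in $t$. Applying (I) at scale $r$, with nodes among these points, we obtain
\[
\sup_X|\Delta_t|=O(r^{s-C})=O(t^{(s-C)/C'}).
\]
By the characterization of H\"older spaces through finite differences, the curves $\tau\mapsto\psi(\exp(\tau Y)y)$ are uniformly $C^k$ for $k<(s-C)/C'$. As $s$ and $Y$ are arbitrary, $\psi$ is smooth by (S).

It remains to show that $J=|\det D\psi|$ does not vanish. By Sard's theorem, the open $g$-invariant set $\{J>0\}$ is nonempty, so it has full measure. We have $J(gy)=e^{A(y)}J(y)$, where $A=\log|\det Df|\circ\psi$ is smooth. Let $v\in N^s$. Almost every $y$ returns infinitely often to a compact subset of $\{J>0\}$. Passing to the limit along these returns gives
\[
J(vy)=J(y)\exp\sum_{j\ge0}\big(A(g^jy)-A(g^j(vy))\big)\ge c(v)J(y).
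\]
By continuity, the inequality holds for every $y$. So $\{J>0\}$ is invariant under $N^s$, and it equals $X$ by minimality. Thus $\psi$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g$ be a nonzero element of $\Z^2$. By Proposition \ref{leaves}, applied to $g$ and to $g^{-1}$, the map $\psi=\phi^{-1}$ is smooth along $N^s$ and $N^u$. By Theorem \ref{center} it is a $C^\infty$ diffeomorphism.
\end{proof}

\begin{thebibliography}{RH07}

\bibitem[BJJ]{BJJ} T. Banakh, E. Jab\l o\'nska, W. Jab\l o\'nski, {\em The continuity of additive and convex functions which are upper bounded on non-flat continua in $\R^n$}, Topol. Methods Nonlinear Anal. 54 (2019).

\bibitem[BP]{BP} L. Barreira, Ya. Pesin, {\em Nonuniform hyperbolicity}, Cambridge Univ. Press, 2007.

\bibitem[DK]{DK} D. Damjanovi\'c, A. Katok, {\em Local rigidity of partially hyperbolic actions I. KAM method and $\Z^k$ actions on the torus}, Ann. of Math. 172 (2010).

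\bibitem[FKS]{FKS} D. Fisher, B. Kalinin, R. Spatzier, {\em Global rigidity of higher rank Anosov actions on tori and nilmanifolds}, with an appendix by J. F. Davis, J. Amer. Math. Soc. 26 (2013).

\bibitem[Go]{Go} A. Gogolev, {\em Diffeomorphisms H\"older conjugate to Anosov diffeomorphisms}, Ergodic Theory Dynam. Systems 30 (2010).

\bibitem[GS1]{GS1} A. Gorodnik, R. Spatzier, {\em Exponential mixing of nilmanifold automorphisms}, J. Anal. Math. 123 (2014).

\bibitem[GS2]{GS2} A. Gorodnik, R. Spatzier, {\em Mixing properties of commuting nilmanifold automorphisms}, Acta Math. 215 (2015).

\bibitem[He]{He} M. Herman, {\em Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).

\bibitem[Jo]{Jo} J.-L. Journ\'e, {\em A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KK]{KK} B. Kalinin, A. Katok, {\em Measure rigidity beyond uniform hyperbolicity: invariant measures for Cartan actions on tori}, J. Mod. Dyn. 1 (2007).

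\bibitem[KaSa]{KaSa} B. Kalinin, V. Sadovskaya, {\em Normal forms for non-uniform contractions}, J. Mod. Dyn. 11 (2017); arXiv:1604.03963.

\bibitem[Ka]{Ka} A. Katok, {\em Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979).

\bibitem[KL]{KL} A. Katok, J. Lewis, {\em Global rigidity results for lattice actions on tori and new examples of volume-preserving actions}, Israel J. Math. 93 (1996).

\bibitem[KRH]{KRH} A. Katok, F. Rodriguez Hertz, {\em Arithmeticity and topology of smooth actions of higher rank abelian groups}, J. Mod. Dyn. 10 (2016).

\bibitem[KS94]{KS94} A. Katok, R. Spatzier, {\em Subelliptic estimates of polynomial differential operators and applications to rigidity of abelian actions}, Math. Res. Lett. 1 (1994).

\bibitem[KS97]{KS97} A. Katok, R. Spatzier, {\em Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Proc. Steklov Inst. Math. 216 (1997).

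\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, {\em The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985).

\bibitem[RH05]{RH05} F. Rodriguez Hertz, {\em Stable ergodicity of certain linear automorphisms of the torus}, Ann. of Math. 162 (2005).

\bibitem[RH07]{RH07} F. Rodriguez Hertz, {\em Global rigidity of certain abelian actions by toral automorphisms}, J. Mod. Dyn. 1 (2007).

\bibitem[RHW]{RHW} F. Rodriguez Hertz, Z. Wang, {\em Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. 198 (2014).

\bibitem[Sa]{Sa} S. Sandfeldt, {\em Global rigidity for some partially hyperbolic abelian actions with 1-dimensional center}, arXiv:2401.00654.

\bibitem[Sp]{Sp} R. Spatzier, {\em On the work of Zhiren Wang on rigidity in dynamics}, arXiv:2512.24444.

\bibitem[St]{St} A. Starkov, {\em The first cohomology group, mixing, and minimal sets of the commutative group of algebraic actions on a torus}, J. Math. Sci. 95 (1999).

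\bibitem[Te]{Te} A. Tempelman, {\em Ergodic theorems for group actions}, Kluwer, 1992.

\bibitem[Yo]{Yo} Y. Yomdin, {\em Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
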